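\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\osc}{\operatorname{osc}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}

\title[$L^p$ improving along convex and polynomial curves]{Universal $L^p$ improving for averages along convex and polynomial curves in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the endpoint $L^p\to L^q$ estimate for convolution with affine arclength on an arbitrary convex curve in $\R^d$, with a constant depending only on $d$. More generally, a measure on a convex curve obeys this estimate if and only if it satisfies Oberlin's affine curvature condition. For polynomial curves of degree $N$ we obtain the optimal bound $O(N)$, and we remove the $\epsilon$ from the Lorentz space estimates of Dendrinos--Laghi--Wright and Stovall. The proofs combine an entropy form of Christ's combinatorial argument with a geometric inequality that needs no monotonicity hypothesis.
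\end{abstract}

\maketitle

\section{Introduction and statement of results}

Affine arclength does not depend on the parametrisation of a curve, and it gives little weight to the places where the curve degenerates. Since the work of Drury \cite{Dr}, convolution with this measure has been expected to obey the same $L^p\to L^q$ bounds as in the nondegenerate case, uniformly over large classes of curves. This paper proves such bounds for the class of all convex curves. It also finds the exact Lorentz space estimates for that class and for polynomial curves.

Fix $d\ge2$ and set, once and for all,
\[
D=\frac{d(d+1)}2,\qquad p=\frac Dd=\frac{d+1}2,\qquad q=\frac D{d-1}=\frac{d^2+d}{2d-2}.
\]
For a $C^d$ curve $\gamma:I\to\R^d$ let $L=L_\gamma=\det(\gamma',\dots,\gamma^{(d)})$ and
\[
\ca f(y)=\ca_\gamma f(y)=\int_I f(y-\gamma(t))\,|L(t)|^{1/D}\,dt .
\]
The central estimate is
\begin{equation}\label{main}
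\|\ca f\|_{L^q(\R^d)}\le C\|f\|_{L^p(\R^d)}.
\end{equation}
It is invariant under affine maps of the curve, and the other $L^p$ improving estimates follow from it by duality and interpolation.

For the moment curve $(t,\dots,t^d)$, Christ \cite{C1} proved \eqref{main} in restricted weak type form in every dimension, and Stovall \cite{S1} proved the strong type. For polynomial curves, with $C$ depending on the degree, \eqref{main} is due to Oberlin \cite{O2} when $d=2$ and to Dendrinos, Laghi and Wright \cite{DLW} when $d=3$. The main theorem of \cite{DLW} says that, for $d=2,3$ and every $\epsilon>0$,
\begin{equation}\label{dlw}
\ca:L^p\to L^{q,p+\epsilon}\qquad\text{and}\qquad \ca:L^{q'}\to L^{p',q'+\epsilon}.
\end{equation}
Stovall \cite{S2} treated $d\ge4$, showing that $\ca:L^{p,u}\to L^{q,v}$ when $u<q$, $v>p$ and $u<v$. See \cite{CDSS} for operators without translation invariance. Endpoint Lorentz bounds were known in the plane \cite{BOS,O2} and for nondegenerate curves in $\R^3$ \cite{BS}.

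Less is known for other curves. Oberlin \cite{O3} asked for uniform estimates for $(t,\dots,t^{d-1},\varphi(t))$ with $\varphi^{(d)}$ positive and monotone. He obtained some for $d\le4$ under a further log-concavity hypothesis. Dendrinos and Stovall \cite{DS} proved the restricted weak type estimate in all dimensions when certain quotients of minors of $(\gamma',\dots,\gamma^{(d)})$ are log-concave. They also proved \eqref{main} for monomial-like curves, with a constant depending on the exponents. They left open the uniformity of \eqref{main} for $(t^n,t^{n+1})$ and its validity for $(e^{-1/t},te^{-1/t})$.

Some hypothesis is needed, since \eqref{main} fails for a helix. We call a continuous curve $\gamma:I\to\R^d$ \emph{convex} if
\[
\det\bigl(\gamma(t_1)-\gamma(t_0),\dots,\gamma(t_d)-\gamma(t_0)\bigr),\qquad t_0<\dots<t_d,
\]
does not change sign. This holds if $\gamma$ meets every hyperplane at most $d$ times. It holds for $(t,\dots,t^{d-1},\varphi(t))$ whenever $\varphi^{(d)}\ge0$. On $(0,\infty)$ it holds for all monomial curves with real exponents and for $(e^{-1/t},te^{-1/t})$. For a Borel measure $\mu$ on $I$ put
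\[
\ca_\mu f(y)=\int_If(y-\gamma(t))\,d\mu(t),\qquad [\mu]=\sup_R\frac{\mu(\gamma^{-1}(R))}{|R|^{1/D}},
\]
where $R$ runs over parallelepipeds. Finiteness of $[\mu]$ is Oberlin's affine curvature condition \cite{O1}.

\begin{thm}\label{convex}
Let $\gamma:I\to\R^d$ be convex.
\begin{enumerate}
\item[(a)] If $\gamma$ is of class $C^d$, then $\|\ca f\|_{L^q}\le C_d\|f\|_{L^p}$. If $d\ge3$, then moreover
\[
\|\ca f\|_{L^{q,p}}\le C_d\|f\|_{L^p}.
\]
\item[(b)] With no smoothness assumption, the same estimates hold for every $\ca_\mu$, with $C_d[\mu]$ in place of $C_d$. Conversely, $[\mu]\le C_d\|\ca_\mu\|_{L^p\to L^q}$.
\end{enumerate}
\end{thm}

In the plane this is close to results of Oberlin \cite{O1} and Gressman \cite{G} on hypersurfaces, so its main content is for $d\ge3$.

\begin{cor}\label{degree}
If $\gamma$ is a polynomial curve of degree at most $N$, the estimates in Theorem \ref{convex}(a) hold with constant $C_dN$.
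\end{cor}

\begin{thm}\label{poly}
If $\gamma$ is a polynomial curve of degree at most $N$, then
\[
\|\ca f\|_{L^{q,r}}\le C_{d,N}\|f\|_{L^{p,r}},\qquad p\le r\le q.
\]
\end{thm}

The case $r=p$ and the dual of the case $r=q$ are the two estimates \eqref{dlw} with $\epsilon=0$, now in every dimension. None of the Lorentz exponents in either theorem can be improved, and neither can the factor $N$ in Corollary \ref{degree}. We do not determine the growth in $N$ of the constant in Theorem \ref{poly}, except when $r=p$ and $d\ge3$.

As in \cite{C1}, we move back and forth along the curve and estimate a Jacobian. We replace Christ's refinements by a reversible random walk and work with entropies. The duality between entropy and $L^p$ inequalities is standard \cite{CC}, and such walks are familiar from work on Sidorenko's conjecture \cite{Sz}. Reversibility lets us dispense with Christ's band structures, which \cite{DS} avoids in another way, by ordering the parameters. As in \cite{C2}, strong type and Lorentz bounds come from a gain that appears when different scales interact.

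In \S2 we set up the walk, and in \S3 we prove the geometric inequality. Strong type estimates are proved in \S4 and Lorentz estimates in \S5. In \S6 we pass to general convex curves, and in \S7 we discuss sharpness.

\emph{Notation.} Constants $C$, and those implicit in $\lesssim$ and $\sim$, depend only on $d$, and also on $N$ in the proof of Theorem \ref{poly}. Constants $C_\epsilon$ may depend on $\epsilon$ as well. We write $[s,t]$ for the interval with endpoints $s,t$ in either order, and $x_+=\max(x,0)$.

\section{An entropy form of Christ's argument}

In this section $I$ is compact, $\gamma$ is smooth, $L$ does not vanish, and
\[
J(t_1,\dots,t_d)=\det(\gamma'(t_1),\dots,\gamma'(t_d))
\]
is nonzero whenever the $t_i$ are distinct. We write $h$ for differential entropy and $H$ for discrete entropy. Jensen's inequality gives $\E\log k(U)+h(U)\le\log\int k$ for $k\ge0$, and likewise in the discrete case. We also need a one-sided version.

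\begin{lem}\label{gibbs}
Suppose that $U$ has conditional density $\rho$ given a $\sigma$-field $\mathcal G$. Let $k\ge0$ be a function determined by $\mathcal G$, with $\int k\le M$. Then
\[
\E\bigl(\log k(U)-\log\rho(U)\bigr)_+\le\log(1+M).
\]
\end{lem}

\begin{proof}
Apply Jensen's inequality to $\log(1+k(U)/\rho(U))$.
\end{proof}

Let $f,g\ge0$ be bounded Borel functions of bounded support with $\langle\ca f,g\rangle>0$. Let $(Y,T)$ have the density
\[
\rho(y,t)=f(y-\gamma(t))\,g(y)\,|L(t)|^{1/D}/\langle\ca f,g\rangle,
\]
and put $X=Y-\gamma(T)$. We call $e=(X,T,Y)$ an \emph{edge}, with one endpoint of \emph{type} $X$ and one of type $Y$. Write $\rho_X,\rho_Y,\rho_T$ for the marginal densities, and $\rho(t|X),\rho(t|Y)$ for the conditional densities of $T$. The joint and marginal densities are bounded and have bounded support, so their logarithms are integrable random variables. Note that $h(X,T)=h(Y,T)$. With
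\[
\ch=D\,h(Y,T)+\E\log|L(T)|
\]
we have
\begin{equation}\label{logpair}
\log\langle\ca f,g\rangle=\E\log f(X)+\E\log g(Y)+\ch/D .
\end{equation}
Since $\E\log f(X)+h(X)/p\le\log\|f\|_p$, and similarly for $g$, the estimate \eqref{main} follows from
\begin{equation}\label{S}
\ch\le d\,h(X)+(D-d+1)h(Y)+C.
\end{equation}

For Lorentz estimates it suffices to take $f=\sum c_m\chi_{E_m}$, a finite sum over $m\in\Z$ with disjoint bounded sets $E_m$ of measure at most $e^m$, and to use the norm $\|(c_me^{m/p})\|_{\ell^r}$. Indeed, a general $f\ge0$ is dominated by the infinite sum with $c_m=f^*(e^{m-1})$ and $E_m=\{f^*(e^m)<f\le c_m\}$, for which this norm is $\lesssim\|f\|_{p,r}$. Define the \emph{level function} $\Lambda_X$ to be $m$ on $E_m$. Treat $g\in L^{q',r'}$ in the same way, with level function $\Lambda_Y$. We regard both as random variables. By Jensen's inequality,
\begin{equation}\label{levels}
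h(X)\le\E\Lambda_X+H(\Lambda_X),\qquad h(Y)\le\E\Lambda_Y+H(\Lambda_Y),
\end{equation}
and $\E\log f(X)+\E\Lambda_X/p+H(\Lambda_X)/r\le\log\|(c_me^{m/p})\|_{\ell^r}$. So, by \eqref{logpair} and duality, $\ca:L^{p,r}\to L^{q,r}$ follows from
\begin{equation}\label{Lr}
\frac\ch D\le\frac{\E\Lambda_X}p+\frac{\E\Lambda_Y}{q'}+\frac{H(\Lambda_X)}r+\frac{H(\Lambda_Y)}{r'}+C .
\end{equation}
This inequality is affine in $1/r$, so only $r=p$ and $r=q$ need be considered.

We now define a random path with vertices $Z_0,\dots,Z_d$ of alternating types. The type of $Z_d$ is at our disposal. Draw $Z_0$ from the marginal law of its type. Having reached $Z_{i-1}$, draw the edge $e_i$ from the law of $e$ conditioned to have $Z_{i-1}$ as its endpoint of that type. Let $T_i$ be the parameter of $e_i$, and $Z_i$ its other endpoint. Every $e_i$ has the law of $e$, and given $Z_k$ the two halves $(e_i)_{i\le k}$ and $(e_i)_{i>k}$ are independent. Hence:
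\begin{quote}
Given $Z_k$ and the whole path on \emph{either} side of it, the parameter of the adjacent edge on the other side has density $\rho(\cdot|Z_k)$.
\end{quote}
We call $Z_1,\dots,Z_{d-1}$ the \emph{inner} vertices. The last vertex is $Z_d=Z_0+\Phi(T_1,\dots,T_d)$, where $\Phi(t)=\sum\pm\gamma(t_i)$ has Jacobian $\pm J$. The next fact is well known; see \cite{DM,DW}.

\begin{lem}\label{mult}
On tuples with distinct entries, $\Phi$ is at most $d!$ to one.
\end{lem}

\begin{proof}
Suppose that $\Phi(s)=\Phi(t)$ and that $s,t$ are ordered in the same way. Then $\int\chi\gamma'=0$, where $\chi=\sum\pm(\chi_{(-\infty,t_i)}-\chi_{(-\infty,s_i)})$. This function is integer valued and compactly supported, with total variation at most $2d$. So it has at most $d$ maximal intervals of constant nonzero sign.

If there are any, subdivide them into exactly $d$ intervals $K_j$. The vectors $\int_{K_j}|\chi|\gamma'$ are independent, because their determinant is the integral of $J\prod|\chi|$ over $\prod K_j$. This contradicts $\int\chi\gamma'=0$. So $\chi=0$ almost everywhere, and $s=t$.
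\end{proof}

Finally, for a function $F$ of the edge, let $\omega_X(F)=\E|F(e)-F(e')|$, where $e,e'$ are conditionally independent copies given their common endpoint of type $X$. This seminorm vanishes on functions of $X$, and
\[
\E\bigl|F-\E[F|X]\bigr|\le\omega_X(F)\le2\E|F|.
\]
Define $\omega_Y$ in the same way.

\section{A geometric inequality}

For polynomial curves we use the following theorem of Dendrinos and Wright \cite{DW}, also stated in \cite[\S2]{S2}. If $\gamma$ has degree at most $N$ and $L\not\equiv0$, then $\R$ is, up to finitely many points, a union of $C_{d,N}$ open intervals on each of which
\begin{equation}\label{DW}
|L(t)|\sim A|t-z|^\kappa,\qquad |J(t_1,\dots,t_d)|\gtrsim\prod_i|L(t_i)|^{1/d}\prod_{i<j}|t_i-t_j| .
\end{equation}
Here $A>0$, $0\le\kappa\le C_{d,N}$, the real number $z$ lies outside the interval, and the implicit constants depend only on $d$ and $N$. It suffices to prove Theorem \ref{poly} on a compact subinterval $I$ of one such interval. We call this the \emph{polynomial case}.

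For general curves we need a substitute for \eqref{DW}. Let $L_k$ be the Wronskian of $\gamma_1',\dots,\gamma_k'$, so that $L_d=L$, and let $L_0=L_{-1}=1$. Call a smooth curve on a compact interval \emph{complete} if $L_1,\dots,L_d$ do not vanish. After changing signs of coordinates they are positive. Put $w_k=L_kL_{k-2}/L_{k-1}^2$, so that
\[
L=\prod_{k=1}^dw_k^{d-k+1}.
\]
Define $J_1=w_d$ and, for $x_1<\dots<x_k$,
\begin{equation}\label{GT}
J_k(x)=\prod_{i=1}^kw_{d-k+1}(x_i)\int_{x_1}^{x_2}\!\cdots\int_{x_{k-1}}^{x_k}J_{k-1}(y)\,dy .
\end{equation}
Then $J=J_d$ on increasing tuples. This classical identity (see \cite{DW} or \cite[\S5]{S2}) follows by induction, on dividing each column of $J$ by its first entry and subtracting consecutive columns. In particular a complete curve is convex and satisfies the assumptions of \S2. We extend $J_k$ symmetrically.

Let $\pi$ be a probability density on $I$. On the set $\{\pi>0\}$ define
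\[
\phi=(\phi_2,\dots,\phi_d),\qquad\phi_k=\log(w_k/\pi).
\]
We use the maximum norm on $\R^{d-1}$. For $0<\epsilon\le1/2$ and $\pi(s)>0$, let $\nu_s$ be the measure
\[
d\nu_s(t)=e^{-\epsilon|\phi(t)-\phi(s)|}\pi(t)\,dt .
\]
For a $d$-tuple of points put $\osc=\max_{i,j}|\phi(t_i)-\phi(t_j)|$.

\begin{lem}\label{geom}
Let $\gamma$ be complete. There is a function $\xi\ge0$ with $\int\xi\pi\le C_\epsilon$ such that, for all distinct $t_1,\dots,t_d\in\{\pi>0\}$,
\begin{multline}\label{G}
\log|J(t_1,\dots,t_d)|\ge\sum_i\Bigl(\frac1d\log|L(t_i)|-\frac{d-1}2\log\pi(t_i)-\xi(t_i)\Bigr)\\
+\sum_{i<j}\log\nu_{t_1}([t_i,t_j])+\Bigl(\frac1{d!}-C\epsilon\Bigr)\osc .
\end{multline}
\end{lem}

The constants do not depend on $\gamma$ or $\pi$. The last term is a gain, and it will pay for all the losses caused by the irregularity of the $w_k$.

\begin{proof}
\textbf{Step 1: points of density.} For $c\in\Z^{d-1}$ let $G_c=\{\phi\in c+[0,1)^{d-1}\}$ and $d\nu^c=e^{-\epsilon|\phi-c|}\pi\,dt$. For $0<\theta<1$ set $G_c^0=G_c$ and
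\[
G_c^{j+1}=\{t\in G_c^j:\ \nu^c(G_c^j\cap K)\ge\theta\nu^c(K)\text{ for all intervals }K\text{ with }t\in K\subset I\}.
\]
These sets grow as $\theta$ decreases. The set $G_c^j\setminus G_c^{j+1}$ is covered by relatively open intervals violating the inequality, and any finite family of intervals has a subfamily with the same union and overlap at most two. Hence $\nu^c(G_c^j\setminus G_c^{j+1})\le2\theta\nu^c(I)$.

Now $\sum_c\nu^c(I)\le C_\epsilon$, and $\pi\,dt\le2\,d\nu^c$ on $G_c$. So the complement of $\bigcup_cG_c^{d-1}$ has $\pi$-measure at most $C_\epsilon\theta$. Let $\theta(t)$ be the largest $\theta\in\{1/2,1/4,\dots\}$ for which $t\in\bigcup_cG_c^{d-1}$, or zero if there is none. Then $\int\pi\log(1/\theta(t))\,dt\le C_\epsilon$. We take $\xi=C\log(1/\theta(t))$ with $C$ large.

\textbf{Step 2: bounding \eqref{GT} from below.} Fix $t_1,\dots,t_d$. Let $\nu=\nu_{t_1}$ and $\theta=\min\theta(t_i)$, which we may assume positive. Write $H_i^j=G_c^j$ for the $c$ with $t_i\in G_c$; thus $t_i\in H_i^{d-1}$. For these $c$, the measures $\nu^c$ and $\nu$ agree up to a factor $e^{\epsilon(1+\osc)}$. So, with $\eta=\theta e^{-2\epsilon(1+\osc)}$,
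\begin{equation}\label{dens}
\nu(H_i^j\cap K)\ge\eta\,\nu(K)\quad\text{whenever the interval $K\subset I$ meets }H_i^{j+1}.
\end{equation}
Fix a chain $S_1\subset\dots\subset S_d=\{1,\dots,d\}$ with $|S_l|=l$, and put
\[
F_k=\sum_{l<k}\sum_{i\in S_l}\phi_{d-l+1}(t_i).
\]
Write $V(x)=\prod_{i<j}\nu([x_i,x_j])$. We claim that for distinct points $x_i\in H_i^{k-1}$, $i\in S_k$,
\begin{equation}\label{claim}
J_k(x)\gtrsim\eta^C\,e^{F_k}\,V(x)\prod_{i\in S_k}w_{d-k+1}(x_i).
\end{equation}
This is trivial for $k=1$. For $k>1$, list the points in order as $x_{(1)}<\dots<x_{(k)}$, and let $K_j=[x_{(j)},x_{(j+1)}]$. Exactly one point has its label outside $S_{k-1}$. Give each $K_j$ the label of its endpoint farther from that point. This is a bijection between the $K_j$ and $S_{k-1}$.

If $K_j$ has label $i$, restrict the variable $y_j$ in \eqref{GT} to those points of $H_i^{k-2}\cap K_j$ whose $\nu$-distance from both ends of $K_j$ is at least $\eta\nu(K_j)/4$. By \eqref{dens}, these form a set of $\nu$-measure at least $\eta\nu(K_j)/2$. On this set
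\[
w_{d-k+2}(y_j)\,dy_j\ge e^{\phi_{d-k+2}(t_i)-1}\,d\nu(y_j).
\]
Moreover $\nu([y_j,y_l])\ge\frac\eta4\nu([x_{(j)},x_{(l+1)}])$ for $j<l$, and
\[
\prod_j\nu(K_j)\prod_{j<l}\nu([x_{(j)},x_{(l+1)}])=V(x).
\]
Inserting the case $k-1$ of \eqref{claim} into \eqref{GT} proves the claim.

\textbf{Step 3: choosing the chain.} The mean of $F_d$ over the $d!$ chains satisfies
\begin{align*}
\sum_i\log w_1(t_i)+\operatorname{mean}F_d&=\sum_i\Bigl(\log w_1(t_i)+\sum_{k=2}^d\frac{d-k+1}d\phi_k(t_i)\Bigr)\\
&=\sum_i\Bigl(\frac1d\log L(t_i)-\frac{d-1}2\log\pi(t_i)\Bigr).
\end{align*}
For any $i\ne j$ and $l<d$, there are two chains which differ only by exchanging $i$ and $j$ in $S_l$. Their values of $F_d$ differ by $\phi_{d-l+1}(t_i)-\phi_{d-l+1}(t_j)$. Hence $\max F_d-\min F_d\ge\osc$, and therefore $\max F_d\ge\operatorname{mean}F_d+\osc/d!$. Apply \eqref{claim} with $k=d$, $x_i=t_i$ and a maximising chain to obtain \eqref{G}.
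\end{proof}

\section{Strong-type inequalities}

We treat two cases together. In the \emph{complete case}, $\gamma$ is complete and we apply Lemma \ref{geom} with $\pi=\rho_T$. In the polynomial case we put $\pi=1$ and $\phi=0$, so that every $\nu_s$ is Lebesgue measure. Then \eqref{G} holds with $\xi$ constant, by \eqref{DW}.

Define the following functions of an edge and its endpoints:
\begin{gather*}
u(e,Z)=\log\frac{\pi(T)}{\rho(T|Z)},\qquad a(e)=u(e,X),\qquad b(e)=u(e,Y),\\
\psi(e)=\frac1d\log|L(T)|-\frac{d+1}2\log\pi(T).
\end{gather*}
For the random path, let $\osc$ refer to $(T_1,\dots,T_d)$, and put
\[
\ell_{ij}=\log\nu_{T_1}([T_i,T_j]).
\]
Let $\ck=\{d-2,d-1\}\setminus\{0\}$. The vertices $Z_k$, $k\in\ck$, represent once each type that occurs among the inner vertices. For $k\in\ck$ put
\[
\omega_k=\E|u(e_{k+1},Z_k)-u(e_k,Z_k)|,\qquad\Delta_k=\bigl(\ell_{k,k+1}-u(e_k,Z_k)\bigr)_+ .
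\]
Thus $\omega_k$ is $\omega_X(a)$ or $\omega_Y(b)$, according to the type of $Z_k$. Let $\omega$ denote $\omega_X$ or $\omega_Y$, according to the type of $Z_{d-1}$.

We use two choices of a function $\Lambda$ on vertices of the type of $Z_d$, each with a corresponding total fluctuation $\Omega$.
\begin{itemize}
\item[(A)] $\Lambda$ is minus the logarithm of the density of $Z_d$, and $\Omega=\E\osc+\sum_{k\in\ck}\omega_k$.
\item[(B)] $\Lambda$ is the level function, and $\Omega=\E\osc+\sum_{k\in\ck}\omega_k+\omega(\Lambda)$.
\end{itemize}
In both cases $\Omega$ is finite and independent of $\epsilon$. The symbol $\ce$ stands for any quantity of the form $C_\epsilon+C\epsilon\Omega$, with $C$ independent of $\epsilon$. For random variables we write
\[
U\succeq U'\qquad\text{if}\qquad\E(U'-U)_+\le\ce .
\]
This relation is transitive, and is preserved by sums and minima of boundedly many terms.

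\begin{lem}\label{sep}
If $i<j$, then $\ell_{ij}\succeq u(e_i,Z_i)$ and $\ell_{ij}\succeq u(e_j,Z_{j-1})$. In the polynomial case, also $\log|T_i-z|\succeq u(e_i,Z_i)$ for $1\le i<d$.
\end{lem}

\begin{proof}
We prove the first statement; the second is symmetric. Condition on $Z_i$ and the later edges. Then $T_j$ is fixed and $T_i$ has density $\rho(\cdot|Z_i)$. Write $u=u(e_i,Z_i)$ and $\bar u=\E[u|Z_i]$. Let $n$ be the density of $\nu_{T_j}$, and let $R(t)=\nu_{T_j}([T_j,t])$. Substituting $R$ for $t$ on each side of $T_j$ shows that
\[
k(t)=\frac{n(t)}{R(t)}\,e^{-\epsilon|\log R(t)-\bar u|}
\]
has integral at most $4/\epsilon$. Put $\ell=\log R(T_i)$ and $\tilde u=\log(n(T_i)/\rho(T_i|Z_i))$. By Lemma \ref{gibbs},
\[
\tilde u-\ell\le\epsilon|\ell-\bar u|+\xi',\qquad\text{where }\xi'\ge0\text{ and }\E\xi'\le C_\epsilon .
\]
Where $\ell<\tilde u$ we have $|\ell-\bar u|\le(\tilde u-\ell)+|\tilde u-\bar u|$. Since $\epsilon\le1/2$, it follows that
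\[
(\tilde u-\ell)_+\le2\epsilon|\tilde u-\bar u|+2\xi' .
\]
Finally $|\tilde u-u|$ and $|\ell-\ell_{ij}|$ are at most $\epsilon\osc$, and $\E|u-\bar u|\le\Omega$ because $Z_i$ is inner. This proves the first statement. For the last, use the same argument with $n=1$ and $R(t)=|t-z|$.
\end{proof}

The next lemma takes the place of the band structure argument.

\begin{lem}\label{vand}
We have $\sum_{i<j}\ell_{ij}\succeq W+\sum_{k\in\ck}\Delta_k$, where $W$ is a fixed sum of $D-d$ terms of the form $a(e_i)$ or $b(e_i)$. The number of terms of the first form is the number of inner vertices of type $X$. The edge $e_d$ enters $W$ only through $u(e_d,Z_{d-1})$.
\end{lem}

\begin{proof}
Let $i<j$. If $Z_i$ has type $Y$, use $\ell_{ij}\succeq b(e_i)$. If not, but $Z_{j-1}$ has type $Y$, use $\ell_{ij}\succeq b(e_j)$.

The remaining pairs are grouped by their first index $i$, for which $Z_i$ is an inner vertex of type $X$. The second index runs through $j=i+1,i+3,\dots,j^*$, where $Z_{j^*-1}$ is the last inner vertex of type $X$. Fix such an $i$. For $j$ in this list put $m_j=\min(\ell_{ij},\ell_{i,j+2},\dots,\ell_{ij^*})$. Since $\ell_{ij}+m_{j+2}=m_j+\max(\ell_{ij},m_{j+2})$ for $j<j^*$, telescoping gives
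\[
\sum_j\ell_{ij}=m_{i+1}+\sum_{j<j^*}\max(\ell_{ij},m_{j+2}),
\]
with both sums over the list. By Lemma \ref{sep}, $m_{i+1}\succeq a(e_i)$. The triangle inequality gives $\max(\ell_{ij},\ell_{ij'})\ge\ell_{jj'}-\log2$. For $j<j^*$ the vertex $Z_j$ is inner and of type $Y$, so
\[
\max(\ell_{ij},m_{j+2})\ge\min_{j'>j}\ell_{jj'}-\log2\succeq b(e_j).
\]
Thus each group contributes one term per pair, and exactly one of these is of the form $a(e_i)$.

For $k\in\ck$, the pair $(k,k+1)$ was estimated on its own, by $u(e_k,Z_k)$. We may therefore keep its excess $\Delta_k$.
\end{proof}

Now define
\begin{equation}\label{sigma}
\sigma=\Lambda(Z_d)-\sum_{i=1}^d\psi(e_i)-\sum_{i=1}^du(e_i,Z_{i-1})-W .
\end{equation}
The last two expressions contain $D$ terms $a$ or $b$ in all. The number of terms $a$ is the number of vertices of type $X$ among $Z_0,\dots,Z_{d-1}$, plus the number among $Z_1,\dots,Z_{d-1}$. This is $d$ if $Z_d$ has type $Y$, and $d-1$ if it has type $X$. We have $\E a=h(Y,T)-h(X)+\E\log\pi(T)$, and similarly for $b$. So $\pi$ cancels in the expectation of \eqref{sigma}, and
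\begin{equation}\label{Esigma}
\E\sigma=\begin{cases}\E\Lambda+d\,h(X)+(D-d)h(Y)-\ch&\text{if $Z_d$ has type $Y$},\\
\E\Lambda+(d-1)h(X)+(D-d+1)h(Y)-\ch&\text{if $Z_d$ has type $X$}.\end{cases}
\end{equation}

\begin{prop}\label{path}
In both (A) and (B), $\E\sigma\ge-\ce$. If $\E\sigma\le0$, then
\begin{equation}\label{stab}
\E|\sigma|+\E\osc+\sum_{k\in\ck}(\E\Delta_k+\omega_k)\le\ce .
\end{equation}
\end{prop}

\begin{proof}
Given $Z_0$, the tuple $(T_1,\dots,T_d)$ has density $\prod\rho(T_i|Z_{i-1})$. For $k\ge0$ on $\R^d$, Lemma \ref{mult} gives $\int k(Z_0+\Phi(t))|J(t)|\,dt\le d!\int k$. So if $k$ is determined by $Z_0$ and $\int k\le C_\epsilon$, Lemma \ref{gibbs} yields
\[
-\log k(Z_d)\succeq\log|J(T_1,\dots,T_d)|+\sum_i\bigl(u(e_i,Z_{i-1})-\log\pi(T_i)\bigr).
\]
In (A) take $k=e^{-\Lambda}$. In (B) take $k=e^{-\Lambda-\epsilon|\Lambda-\bar\Lambda|}$ on the domain of $\Lambda$, and $k=0$ elsewhere. Here $\bar\Lambda=\Lambda(Z_0)$ for even $d$, and $\bar\Lambda=\E[\Lambda(Z_1)|Z_0]$ for odd $d$. Then $\int k\le\sum_me^{-\epsilon|m-\bar\Lambda|}\le C_\epsilon$. Moving along the path two edges at a time gives $\E|\Lambda(Z_d)-\bar\Lambda|\le d\,\omega(\Lambda)$.

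In either case $\Lambda(Z_d)\succeq-\log k(Z_d)$. Combining this with \eqref{G} and Lemma \ref{vand}, we obtain
\[
\sigma\succeq\frac{\osc}{d!}+\sum_{k\in\ck}\Delta_k\ge0 .
\]
This proves everything except the bound for $\omega_k$. By Lemma \ref{sep},
\[
\Delta_k\succeq\bigl(u(e_{k+1},Z_k)-u(e_k,Z_k)\bigr)_+ ,
\]
and by symmetry the right side has expectation $\omega_k/2$.
\end{proof}

We will use Proposition \ref{path} in the following way. If $\Omega\le\ce=C_\epsilon+C\epsilon\Omega$, then fixing $\epsilon$ small gives $\Omega\le C$, and hence $\E\sigma\ge-C$.

Take (A), with $Z_d$ of type $Y$. Either $\E\sigma>0$, or \eqref{stab} gives $\Omega\le\ce$. In both cases $\E\sigma\ge-C$. Since $\E\Lambda=h(Y)$, by \eqref{Esigma} this is exactly \eqref{S}. We have proved \eqref{main} for complete curves, with a constant depending only on $d$.

\section{Lorentz space estimates}

We now take (B), so that $\omega(\Lambda)$ has to be controlled too. Replace $e_d$ by a conditionally independent copy given $Z_{d-1}$. This preserves the law of $\sigma$. In \eqref{sigma} it changes only $\Lambda(Z_d)-\psi(e_d)$ and at most $d$ copies of $u(e_d,Z_{d-1})$. Hence, by \eqref{stab},
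\begin{equation}\label{last}
\omega(\Lambda-\psi)\le2\E|\sigma|+d\,\omega_{d-1}\le\ce\qquad\text{if }\E\sigma\le0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{poly}]
Let $Z_d$ have either type. We claim that $\E\sigma\ge-C$, and we may assume that $\E\sigma\le0$. Let $\tau(t)=\log|t-z|$. If $\tau(T_d)\ge\tau(T_{d-1})+\log2$, then $\ell_{d-1,d}\ge\tau(T_d)-\log2$. Therefore, in all cases,
\[
\bigl(\tau(T_d)-\tau(T_{d-1})\bigr)_+\le\log2+\Delta_{d-1}+\bigl(u(e_{d-1},Z_{d-1})-\tau(T_{d-1})\bigr)_+ .
\]
By Lemma \ref{sep} and \eqref{stab}, $\omega(\tau)\le\ce$. By \eqref{DW}, $\psi$ differs from $\kappa\tau/d$ by a constant and a bounded term, so $\omega(\psi)\le\ce$. Now \eqref{last} gives $\omega(\Lambda)\le\ce$. Thus $\Omega\le\ce$, and the claim follows.

Insert \eqref{levels} into \eqref{Esigma}. When $Z_d$ has type $Y$ we get \eqref{Lr} for $r=p$, and when it has type $X$ we get \eqref{Lr} for $r=q$.
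\end{proof}

For a complete curve the $\omega(\psi)$ term cannot be estimated in this way. When $d\ge3$ we can eliminate $\psi$ instead.

\begin{prop}\label{complete}
The estimates of Theorem \ref{convex}(a) hold for complete curves.
\end{prop}

\begin{proof}
Only the Lorentz estimate for $d\ge3$ remains. Let $Z_d$ have type $Y$, so that $\Lambda=\Lambda_Y$ and $\omega=\omega_X$. Let $P(m)$ be the probability that $\Lambda=m$, and put
\[
\zeta=\log\rho_Y(Y)+\Lambda-\log P(\Lambda).
\]
Then $\E\zeta=\E\Lambda+H(\Lambda)-h(Y)\ge0$. Lemma \ref{gibbs}, with $k=P(\Lambda)e^{-\Lambda}$, gives $\E(-\zeta)_+\le\log2$.

It suffices to prove that $\E\sigma+\E\zeta\ge-C$. Indeed, since $D-d\ge1$, \eqref{Esigma} then gives
\[
\ch\le\E\Lambda+d\,h(X)+(D-d)\bigl(\E\Lambda+H(\Lambda)\bigr)+C,
\]
and with \eqref{levels} this is \eqref{Lr} for $r=p$. So assume that $\E\sigma+\E\zeta\le0$. Then \eqref{stab} and \eqref{last} hold, and $\E|\zeta|\le\ce$. We derive two more relations.

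First, write $\sigma=\sum_iF_i(e_i)$, assigning $\Lambda(Z_d)$ to the last edge. Let
\[
R_k(Z_k)=\E\Bigl[\sum_{i>k}F_i(e_i)\Bigm|Z_k\Bigr],\qquad R_d=0 .
\]
By the Markov property,
\[
\sum_{i>k}F_i(e_i)-R_k(Z_k)=\sigma-\E[\sigma|Z_0,e_1,\dots,e_k].
\]
So $F_k(e_k)-R_{k-1}(Z_{k-1})+R_k(Z_k)$ has $L^1$ norm at most $4\E|\sigma|$. Also $\E|R_0(Z_0)|\le\E|\sigma|$. Each of these bounds involves only one edge, and all edges have the same law. We may therefore apply them all to the single edge $e$. On adding, the $R_k$ cancel, and we find that $\E|\sum_kF_k(e)|\le\ce$. In particular
\begin{equation}\label{rel1}
\omega\bigl(\Lambda-d\psi-da-(D-d)b\bigr)\le\ce .
\end{equation}

Second, $b-a=\log\rho_Y(Y)-\log\rho_X(X)$, so
\[
b+\Lambda=a+\zeta+\log P(\Lambda)-\log\rho_X(X).
\]
The last term is a function of $X$. To handle $\log P(\Lambda)$, let $\Lambda'$ be the level of a conditionally independent copy of $Y$ given $X$. The probability that $(\Lambda,\Lambda')=(m,m')$ is at most $P(m)$. Hence
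\[
\E\Bigl[\frac{P(\Lambda')}{P(\Lambda)}e^{-\epsilon|\Lambda-\Lambda'|}\Bigr]\le\sum_{m,m'}P(m')e^{-\epsilon|m-m'|}\le C_\epsilon .
\]
By Jensen's inequality and symmetry,
\[
\omega(\log P(\Lambda))=2\E\bigl(\log P(\Lambda')-\log P(\Lambda)\bigr)_+\le C_\epsilon+2\epsilon\,\omega(\Lambda).
\]
Since $\omega(a)=\omega_{d-1}\le\ce$, we conclude that
\begin{equation}\label{rel2}
\omega(b+\Lambda)\le\ce .
\end{equation}

Use \eqref{last} and \eqref{rel2} to replace $\psi$ by $\Lambda$ and $b$ by $-\Lambda$ in \eqref{rel1}, and discard $a$. The result is
\[
(D-2d+1)\,\omega(\Lambda)\le\ce .
\]
The coefficient is $(d-1)(d-2)/2$, which is at least one. So $\Omega\le\ce$, and $\E\sigma\ge-C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{degree}]
We may assume that $L\not\equiv0$. Then $\gamma_1',\dots,\gamma_d'$ are linearly independent, so each $L_k$ is a nonzero polynomial, of degree at most $kN$. Their zeros cut $\R$ into at most $DN+1$ intervals, and $\gamma$ is complete on every compact subinterval of these. Apply Proposition \ref{complete} and add, noting that $L^{q,p}$ is normable.
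\end{proof}

\section{General convex curves}

We smooth an inscribed polygon with a Gaussian kernel, a standard device in the theory of total positivity \cite{KS}.

\begin{lem}\label{smooth}
Let $x_1,\dots,x_M\in\R^d$ and $P_j=(1,x_j)$. Suppose that the determinants $\det(P_{j_0},\dots,P_{j_d})$, $j_0<\dots<j_d$, are nonnegative and not all zero. Put
\[
\tilde\gamma(t)=\sum_j\theta_j(t)x_j,\qquad\theta_j(t)=\frac{e^{-(j-t)^2/2}}{\sum_le^{-(l-t)^2/2}},\qquad t>0 .
\]
Then $L_{\tilde\gamma}(t)\gtrsim\det(P_j,\dots,P_{j+d})$ for $t\in[j,j+1]$ and $1\le j\le M-d$. Moreover $\ca_{\tilde\gamma}$ satisfies the estimates of Theorem \ref{convex}(a).
\end{lem}

\begin{proof}
Let $\Gamma=(\Gamma_0,\dots,\Gamma_d)=\sum_je^{jt-j^2/2}P_j$, so that $(1,\tilde\gamma)=\Gamma/\Gamma_0$. Write $\operatorname{Wr}$ for the Wronskian. By the Cauchy--Binet formula,
\[
L_{\tilde\gamma}=\frac{\operatorname{Wr}(\Gamma_0,\dots,\Gamma_d)}{\Gamma_0^{d+1}}=\sum_{j_0<\dots<j_d}\det(P_{j_0},\dots,P_{j_d})\prod_{i<l}(j_l-j_i)\prod_i\theta_{j_i}.
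\]
For $1\le t\le M$ we have $\theta_j(t)\sim e^{-(j-t)^2/2}$. Keeping one term of the sum proves the first assertion.

The Wronskian of $\Gamma$ is positive at $0$. So the span of the $\Gamma_i$ has a basis $v_0,\dots,v_d$ in which $v_i$ vanishes to order $d-i$ at $0$. We claim that $W_k=\operatorname{Wr}(v_0,\dots,v_k)$ has no zero $t>0$. Otherwise a nonzero linear functional would annihilate the $d+1$ vectors
\[
\Gamma(0),\dots,\Gamma^{(d-k-1)}(0),\ \Gamma(t),\dots,\Gamma^{(k)}(t).
\]
Expand their determinant by Cauchy--Binet. Apart from positive factors, $\det(P_{j_0},\dots,P_{j_d})$ is multiplied by the determinant of the functions $s^m$ $(m<d-k)$ and $s^me^{ts}$ $(m\le k)$ at the points $s=j_0,\dots,j_d$. By Rolle's theorem, a nontrivial combination of these functions has at most $d$ real zeros. So this last determinant is nonzero on all increasing real tuples, and has a constant sign there. Hence the $d+1$ vectors are independent, which proves the claim.

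Write $\Gamma_0=\sum_{i\le m}c_iv_i$ with $c_m\neq0$. Let $Q_k=\operatorname{Wr}(v_0,\dots,v_{k-1},\Gamma_0)$. Then $Q_m=c_mW_m$ has no positive zero. Jacobi's identity gives
\[
(Q_k/W_k)'=W_{k-1}Q_{k+1}/W_k^2,\qquad W_{-1}=1 .
\]
By Rolle's theorem, $Q_k$ has at most $m-k$ positive zeros for $k\le m$.

The curve $(v_i/\Gamma_0)_{i\ne m}$ is an invertible affine image of $\tilde\gamma$. Its minor $L_k$ equals $\pm Q_k/\Gamma_0^{k+1}$ for $k\le m$, and $\pm c_mW_k/\Gamma_0^{k+1}$ for $k>m$. Thus at most $d^2$ points cut $(0,\infty)$ into intervals on whose compact subintervals this curve is complete. Proposition \ref{complete} and affine invariance finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
For the converse in (b), note that $\ca_\mu\chi_{R-R}\ge\mu(\gamma^{-1}(R))$ on $R$. Since $|R-R|=2^d|R|$ and $1/p-1/q=1/D$, the bound for $[\mu]$ follows.

For the estimates, we may assume that $I$ is compact and, after a reflection, that the determinants defining convexity are nonnegative. Divide $I$ into $n$ closed intervals $K_1<\dots<K_n$ of equal length. Let $\delta_i$ be the maximum of $\det(\gamma(t_1)-\gamma(t_0),\dots,\gamma(t_d)-\gamma(t_0))$ over $t_0\le\dots\le t_d$ in $K_i$. In case (a) let $\mu$ be affine arclength and $B=1$. In case (b) let $B=[\mu]$, which we may assume finite. We claim that, uniformly in $i$,
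\begin{equation}\label{arc}
\mu(K_i)\le CB\,\delta_i^{1/D}+o(1/n)\qquad(n\to\infty).
\end{equation}
In case (a), take equally spaced points with step $s=|K_i|/d$. Passing to iterated differences shows that the determinant is $s^D(L(t_0)+o(1))$, which gives \eqref{arc}. In case (b), Cramer's rule and maximality place $\gamma(K_i)$ in a parallelepiped of volume $2^d\delta_i$, or in a hyperplane if $\delta_i=0$. This gives \eqref{arc} with no error term.

List in order the $n(d+1)$ points $x_j=\gamma(t_j)$ at which the maxima are attained. Let $\tilde\gamma_n$ be the curve of Lemma \ref{smooth}; if all $\delta_i$ vanish, put $\ca_{\tilde\gamma_n}=0$ instead. Let $j_i$ be the first index belonging to $K_i$. For $t\in[j_i,j_i+1]$ we have $L_{\tilde\gamma_n}(t)\gtrsim\delta_i$. Also, by the Gaussian decay of $\theta_j$ and the uniform continuity of $\gamma$, the point $\tilde\gamma_n(t)$ is within $o(1)$ of every point of $\gamma(K_i)$, uniformly in $i$ and $t$. So for continuous $f\ge0$ of compact support, \eqref{arc} gives
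\[
\ca_\mu f(y)\le CB\,\ca_{\tilde\gamma_n}f(y)+o(1).
\]
Lemma \ref{smooth} and Fatou's lemma prove the estimates for such $f$. They extend to lower semicontinuous $f\ge0$ by monotone convergence, and then to all $f\in L^p$ by majorisation.
\end{proof}

\section{Sharpness of Theorems \ref{convex} and \ref{poly}}

Throughout this section $1\le u,v\le\infty$, and constants may depend on these exponents.

\textbf{The exponents in Theorem \ref{poly}.} Let $\gamma$ be any smooth curve with $L\not\equiv0$. We check that $\ca:L^{p,u}\to L^{q,v}$ forces
\begin{equation}\label{nec}
u\le v,\qquad v\ge p,\qquad u\le q .
\end{equation}
Compare \cite[\S7]{DLW} and \cite{S1}. Constants in this example may depend on $\gamma$. We may assume that $\gamma(0)=0$ and that $\gamma'(0),\dots,\gamma^{(d)}(0)$ is the standard basis. For small $0<\alpha\le\beta$ let
\[
F=\{y:|y_k|\le\alpha\beta^{k-1},\ 1\le k\le d\},\qquad E=F-\gamma([0,\beta]).
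\]
Put $m_F=|F|=2^d\alpha^d\beta^{D-d}$ and $m_E=(\beta/\alpha)m_F$. Then $|E|\lesssim m_E$, and $\ca\chi_E\gtrsim\beta$ on $F$. It follows that $\ca(m_E^{-1/p}\chi_E)\gtrsim m_F^{-1/q}\chi_F$.

Add $M$ such examples, translated far apart. The map $(\log\alpha,\log\beta)\mapsto(\log m_E,\log m_F)$ is affine and invertible, and its domain contains arbitrarily large discs. So each of the sequences $m_E$, $m_F$ can be made constant or lacunary, as we please. The norm of the input is $\lesssim M^{1/p}$ or $M^{1/u}$ respectively, and that of the output is $\gtrsim M^{1/q}$ or $M^{1/v}$. Letting $M\to\infty$ gives \eqref{nec}.

Conversely, \eqref{nec} implies that $u\le r\le v$ for some $r\in[p,q]$. So Theorem \ref{poly} contains every true estimate $L^{p,u}\to L^{q,v}$ for polynomial curves.

\textbf{The exponents in Theorem \ref{convex}.} For a large integer $M$, consider the convex curve with
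\[
\gamma'(t)=e^{Mt}(1,t,\dots,t^{d-1}),\qquad0\le t\le1 .
\]
Here $|L|^{1/D}\sim e^{Mt/p}$. For $1\le j\le M$ let $E_j$ be the $\delta$-neighbourhood of $-\gamma([\frac{j-1}M,\frac jM])$. If $\delta$ is small, then $|E_j|\lesssim\delta^{d-1}e^j/M$. So $f=\max_je^{-j/p}\chi_{E_j}$ satisfies
\[
\|f\|_{p,u}\lesssim\delta^{(d-1)/p}M^{1/u-1/p}.
\]
On the other hand $\ca f(y)\gtrsim1$ for $|y|<\delta$, so $\|\ca f\|_{q,\infty}\gtrsim\delta^{d/q}=\delta^{(d-1)/p}$. Hence a bound uniform over convex curves requires $u\le p$. When $d=2$ we have $q=p'$, and by duality such a bound also requires $v\ge q$.

Together with \eqref{nec} and Theorem \ref{convex}, this gives the full answer. The operator maps $L^{p,u}$ to $L^{q,v}$ uniformly over $C^d$ convex curves exactly when
\[
u\le p\le v\quad(d\ge3),\qquad\qquad u\le p\ \text{ and }\ v\ge q\quad(d=2).
\]
In particular, the first estimate in \eqref{dlw} extends to all convex curves when $d\ge3$, while the second does not.

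\textbf{The factor $N$.} Let $N\ge d$, and let $Q$ be the Chebyshev polynomial of degree $n=\lfloor N/d\rfloor$. On $[-1,1]$ the curve $(Q,Q^2,\dots,Q^d)$ traverses an arc of the moment curve $n$ times. Its operator is $n$ times a fixed nonzero operator, so Corollary \ref{degree} is sharp.

\textbf{The convexity hypothesis.} In Theorem \ref{convex}(b), convexity cannot be replaced by a bound on the number of intersections with hyperplanes. Take $M$ circles of radius $\delta$, with centres $c_j$, tangent to a parabola at $M$ fixed points. Let $\gamma$ follow the parabola and go once round each circle on reaching it. For small $\delta$ no line meets three of the circles, so every line meets the curve in at most six points.

Let $\mu$ be affine arclength on the circles; each has mass $2\pi\delta^{2/3}$. A parallelogram $R$ meeting at most two circles has mass $\lesssim|R|^{1/3}$, by Theorem \ref{convex} applied to one circle at a time. One meeting three circles has area bounded below independently of $\delta$. Thus $[\mu]\lesssim1$ once $\delta$ is small. Now let $f$ be the characteristic function of the union of the discs of radius $2\delta$ about the points $-c_j$. Then $\ca_\mu f(y)\ge2\pi M\delta^{2/3}$ for $|y|\le\delta$, and so
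\[
\|\ca_\mu f\|_3\gtrsim M\delta^{4/3}\gtrsim M^{1/3}\|f\|_{3/2}.
\]

\end{document}
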